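# Anderson duality for twisted equivariant topological modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Tachikawa–Yamashita equivalence $KO((q))/TMF\simeq\Sigma^{-20}I_{\mathbb Z}TMF$ to every compact Lie group and every twist. For simple simply connected groups we construct and classify the twists; the duality exchanges the levels $k$ and $-k-h^\vee$. We also prove the Tachikawa–Yamashita conjecture that the class $e_8$ has a twisted $E_8$-equivariant lift.

## 1. Introduction

### Previous results

The main theorem of Tachikawa and Yamashita [TY] is an equivalence of $TMF$-modules
$$KO((q))/TMF\simeq \Sigma^{-20}I_{\mathbb Z}TMF.\tag{1}$$
It is the periodic form of Stojanoska's self-duality of $Tmf$ [St]. Hill–Meier [HM] and Meier [Me] treat $Tmf_1(n)$. For equivariant $TMF$, the best results I know are these.

- Following Lurie, Gepner and Meier [GM] define the theory on $G$-spaces, and as a genuine $G$-spectrum for abelian $G$. They prove that $TMF^G$ is dualizable for abelian $G$ and conjecture it for all compact Lie groups. The finite case follows from [Lu].
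- A $TMF$-linear duality between the $RO(G)$-degrees $V$ and $-V-\mathfrak g$ is quoted as a fact in [LY, LTY]. I attribute that statement to Gepner and Meier, who have announced a sequel, but I know of no available proof. Together with (1), it would give the $RO(G)$-graded case of Theorem A.
- Twists beyond $RO(G)$ are assumed rather than constructed in [TY]. For tori they are sketched in [GKMP] and taken as a hypothesis in [LS]. Equivariant string Thom isomorphisms are available for a restricted class of groups and conjectured in general [LY].
- The class $e_8\in\pi_{-16}TMF$ with modular form $c_4/\Delta$ is lifted in [TY] to $SU(2)$ and $Spin(4)$. The lift to $E_8$ is conjectured in [TY, §1.4.3].

### New results

Let $G$ be a compact Lie group with adjoint representation $\mathfrak g$. In §3 we construct a commutative algebra $TMF_G$ in genuine $G$-spectra representing the Gepner–Meier theory. Let $\mathcal C_G$ be its category of modules. A *twist* is an invertible object of $\mathcal C_G$.

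For a $TMF$-module $N$, put $N_G=N\otimes_{TMF}TMF_G$. In particular $KO((q))_G$ is equivariant elliptic cohomology with coefficients at the Tate curve; it is not $KO_G((q))$. Let $I_{\mathbb Z}TMF_G\in\mathcal C_G$ represent $M\mapsto I_{\mathbb Z}(M^G)$, where $M^G$ denotes genuine fixed points.

**Theorem A.** For every compact Lie group $G$ there is an equivalence of $TMF_G$-modules
$$KO((q))_G/TMF_G\simeq\Sigma^{\mathfrak g-20}I_{\mathbb Z}TMF_G.$$
That is, naturally in every $M\in\mathcal C_G$,
$$I_{\mathbb Z}(M^G)\simeq \operatorname{Hom}_{TMF_G}\big(M,\ \Sigma^{20-\mathfrak g}\,KO((q))_G/TMF_G\big).$$
If $M$ is dualizable, then $M^G$ is a dualizable $TMF$-module with dual $(\Sigma^{-\mathfrak g}M^\vee)^G$.

The case $G=1$ is (1), which the proof uses. The last assertion contains the conjecture of [GM].

Now let $G$ be simple and simply connected, with dual Coxeter number $h^\vee$. Let $b_G$ be the invariant form on its coroot lattice $\Lambda_G$ for which short coroots have square $2$. If a real representation $V$ has nonzero weights $\pm\chi_i$, define $k(V)$ by $\sum\chi_i\otimes\chi_i=k(V)b_G$. This is the integer $p_1(V)/2$.

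**Theorem B.** Let $G$ be simple and simply connected.

1. The group of twists is $\mathbb Z/576\oplus\mathbb Z$. It is generated by $\Sigma TMF_G$ and a twist $\mathcal L_G$ with underlying module $TMF$. A homomorphism $G'\to G$ of Dynkin index $d$ between such groups pulls $\mathcal L_G$ back to $\mathcal L_{G'}^d$.
2. For every real representation, $\Sigma^VTMF_G\simeq\Sigma^{\dim V}\mathcal L_G^{k(V)}$.
3. Put $N_G(k)=(N\otimes_{TMF}\mathcal L_G^k)^G$. For $k\ge0$, $TMF_G(k)$ is locally free over the moduli stack, of rank the number of dominant weights of level at most $k$. Moreover $TMF_G(0)\simeq TMF$, and $TMF_G(k)=0$ for $-h^\vee<k<0$.
4. For every integer $k$,
$$KO((q))_G(k)/TMF_G(k)\simeq\Sigma^{\dim G-20}I_{\mathbb Z}\,TMF_G(-k-h^\vee).$$

Thus $\mathcal L_G$ is the only twist that restricts to $\Sigma^{\mathbb C^2-4}TMF_{SU(2)}$ on a long-root $SU(2)$. This is the normalization required in [TY], so we write $TMF_G^{n+k\tau}(pt)=\pi_{-n}TMF_G(k)$.

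Let $\Lambda$ be a positive definite unimodular lattice of rank $n$, with a characteristic vector $w$. Take $w=0$ if $\Lambda$ is even. Put
$$\theta_\Lambda=\sum_{\lambda\in\Lambda}(-1)^{(\lambda,w)}q^{(\lambda+w/2)^2/2}e^{2\pi i(\lambda+w/2,z)}.$$

**Theorem C.** Let $G$ be simple, simply connected and simply laced. Each isometric embedding $\Lambda_G\subset\Lambda$ gives a class in $TMF_G^{2n+\tau}(pt)$ whose character is the restriction of $\theta_\Lambda/\eta^{3n}$.

Moreover $TMF_{E_8}(1)\simeq\Sigma^{-16}TMF$. It has a generator $\tilde e_8$ with character $\theta_{E_8}/\Delta$, which restricts to the $SU(2)$-equivariant class $\check e_8$ of [TY].

This proves the conjecture of [TY, §1.4.3]. It also produces the classes predicted in [TY, Appendix A] for lattice vertex superalgebras, with the predicted characters. I do not identify their $2$-torsion images in $KO_G((q))$, and I do not compare $\mathcal L_G$ with Borel-equivariant twists.

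Over $\mathbb C$, the link between levels and Looijenga's line bundle goes back to Grojnowski and Ando. Section 4 uses the localization method of Goresky–Kottwitz–MacPherson. The lattice stabilization in §7 is from [GKMP].

## 2. Notation and quoted results

Let $E\to\mathcal M$ be the universal oriented spectral elliptic curve, with zero section $e$, and let $\mathbb T=U(1)$. A *chart* is a connected affine étale $\operatorname{Spec}R\to\mathcal M$. We use (1) and the following results.

**(I1)** [MM] Global sections give a symmetric monoidal equivalence $\operatorname{QCoh}(\mathcal M)\simeq\operatorname{Mod}_{TMF}$.

**(I2)** [GM] For compact abelian $A$, the flat $\mathcal M$-schemes $E_A=\operatorname{Hom}(\hat A,E)$ are functorial in the orbit stack $\mathbf BA$. For a $G$-space $X$ and a $TMF$-module $N$, put
$$\mathsf H_G(X;N)=\lim_{G/A\to X,\ A\text{ abelian}}\Gamma(E_A,\mathcal O\otimes_{TMF}N).$$
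This sends colimits to limits, and $\mathsf H_G(G\times_HX;N)=\mathsf H_H(X;N)$. For $N=TMF$ it is the Gepner–Meier theory.

For a finite $A$-complex $X$, the corresponding limit of sheaves is an algebra $\mathcal O_A(X)\in\operatorname{QCoh}(E_A)$, and $\mathcal O_A(A/B)$ is the pushforward of $\mathcal O_{E_B}$. Furthermore:

- (a) $\mathcal O_{\mathbb T}$ sends products to tensor products.
- (b) The unit and transfer give $TMF\oplus\Sigma TMF\simeq\Gamma(E,\mathcal O)$. In particular $\Gamma(E,\mathcal O(-e))\simeq\Sigma TMF$.
- (c) $\mathrm{Sp}^G$ is the universal presentably symmetric monoidal category obtained from pointed $G$-spaces by inverting representation spheres.

**(I3)** [MNN, Proposition 5.29] Let $h:\mathcal C\to\mathcal D$ be a symmetric monoidal left adjoint between presentably symmetric monoidal stable categories. If its right adjoint $h^R$ is conservative, preserves colimits and satisfies the projection formula, then $\mathcal D\simeq\operatorname{Mod}_{h^R1}(\mathcal C)$.

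**(I4)** [MS] The group $\operatorname{Pic}(TMF)$ is $\mathbb Z/576$, generated by $\Sigma TMF$. Over an even weakly periodic $E_\infty$-ring with regular noetherian $\pi_0$, every invertible module is Zariski locally a suspension of the ring.

**(I5)** [TY, Appendix C] We have $\pi_0TMF=\mathbb Z[j]$. The groups $\pi_{-12}TMF$ and $\pi_{-16}TMF$ are torsion-free, and $\pi_{-15}TMF$ is torsion.

For a torus $T$, let $Y$ be the classical abelian scheme underlying $E_T$ over a chart. A nonzero character $\chi$ gives a divisor $D_\chi=\ker(\chi:Y\to E)$. We record Néron–Severi classes as symmetric forms on the cocharacter lattice, so that $\mathcal O(D_\chi)$ has class $\chi\otimes\chi$. Positive definite classes are ample.

**(I6)** (Looijenga [Lo] over $\mathbb C$; Davis [D] over a regular base.) Let $G$ be simple and simply connected of rank $r$, with maximal torus $T$ and Weyl group $W$. There is a $W$-linearized line bundle $\Theta$ on $Y$ of class $b_G$, such that each reflection $s_\alpha$ acts trivially on $\Theta|_{D_\alpha}$. The graded ring
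$$\mathsf A=\bigoplus_{k\ge0}H^0(Y,\Theta^k)^W$$
is, locally on the base, polynomial on $r+1$ generators. Their degrees $g_0=1,g_1,\dots,g_r$ are the affine comarks, whose sum is $h^\vee$.

In [D], polynomiality is part of the Friedman–Morgan section theorem; the degrees can be read off over $\mathbb C$. Theorem A needs only $G=SU(n)$. There (I6) is Abel's theorem: $Y/W$ is the projective bundle of effective divisors linearly equivalent to $ne$.

## 3. The genuine spectrum

The following lemma is close to results of [GLP].

**Lemma 3.1.** Let $f:A\to T$ be a homomorphism from a compact abelian Lie group to a torus. For finite $T$-complexes $X,X'$, the natural maps are equivalences:
$$f^*\mathcal O_T(X)\simeq\mathcal O_A(X),\qquad \mathcal O_T(X)\otimes\mathcal O_T(X')\simeq\mathcal O_T(X\times X').$$

*Proof.* Base change holds along any surjection $g:A\to A'$. Indeed, $A'/B=A/g^{-1}B$ and $E_{g^{-1}B}=E_A\times_{E_{A'}}E_B$. It also holds along inclusions into $\mathbb T$, by (I2a) and the projection formula.

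Hence $\mathcal O_A(S(\chi))=\chi^*e_*\mathcal O$ for the unit circle $S(\chi)$ of any character of any $A$. So base change holds for $S(\chi)$ along every homomorphism. The projection formula then gives
$$\mathcal O_A(S(\chi))\otimes\mathcal O_A(Z)\simeq\mathcal O_A(S(\chi)\times Z)$$
for orbits $Z$, and thus for all finite $Z$. Every $T$-orbit is a product of circles $S(\chi_i)$. Both claims follow by induction on cells. ∎

In particular $\mathcal O_T(X)$ is dualizable, and the reduced sheaf of $S^\chi$ is $\chi^*\mathcal O(-e)$.

Call $G$ *admissible* if it is the product of a torus and a simply connected compact group. Call a subgroup *toral* if it is conjugate into the maximal torus $T$. The universal space of the toral family is $\mathsf E=|(G/T)^{\bullet+1}|$.

**Lemma 3.2.** If $G$ is admissible, then $\mathsf H_G(X;N)\simeq\mathsf H_G(X\times\mathsf E;N)$ for all $X$ and $N$.

*Proof.* It suffices to prove $\mathsf H_A(pt;N)\simeq\mathsf H_A(\mathsf E;N)$ for closed abelian $A\subset G$. We induct on $A$, using the descending chain condition. The claim is clear for toral $A$.

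Centralizers of elements of $G$ are connected, by Borel's theorem. So any two commuting elements lie in a torus. If $A$ is not toral, $\pi_0A$ therefore needs at least three generators, and $A$ surjects onto $(\mathbb Z/p)^3$ for some prime $p$. Let $V$ be the sum of the nontrivial characters of this quotient.

For $B\subset A$, consider the Euler map $\mathcal I=\bigotimes_{\chi\subset V}\chi^*\mathcal O(-e)\to\mathcal O$ on $E_B$. It vanishes at every geometric point, because $(\mathbb Z/p)^3$ does not embed in an elliptic curve. It is therefore nilpotent on each affine open, and
$$\lim_m\Gamma(E_B,\mathcal I^m\otimes N)=0.$$
This says that $Z\times S(\infty V)\to Z$ is an $\mathsf H_A(-;N)$-equivalence for $Z=A/B$. The same then holds for all $Z$, in particular for $pt$ and $\mathsf E$.

All isotropy groups of $S(\infty V)$ are proper. By induction, $\mathsf E\times S(\infty V)\to S(\infty V)$ is also an $\mathsf H_A(-;N)$-equivalence. ∎

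**Construction.** Let $G$ be admissible. Fix a chart and an affine open $U\subset Y/W$. Two embeddings of a toral subgroup $A$ into $T$ by conjugation differ by an element of $W$. So $U$ has a well-defined affine preimage $U_A\subset E_A$. For a $G$-space $Z$ with toral isotropy, put
$$C(Z;U)=\lim_{G/A\to Z}\Gamma(U_A,\mathcal O).$$
For finite $X$ we have $C(X\times G/T;U)=\Gamma(U_T,\mathcal O_T(X))$. Hence the schemes $\operatorname{Spec}C((G/T)^{n+1};U)$ glue, as $U$ and the chart vary, to a simplicial spectral $\mathcal M$-scheme $\mathcal R_\bullet$ with $\mathcal R_0=E_T$. By Lemma 3.1 it is a groupoid.

The Bruhat filtration of $G/T$ has complex representation spheres as its quotients. Thus $\mathcal O_T(G/T)$ is locally free of rank $|W|$, and the face maps of $\mathcal R_\bullet$ are finite and faithfully flat. Define
$$\mathcal Q_G=\operatorname{Tot}\operatorname{QCoh}(\mathcal R_\bullet).$$
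The restriction $\pi^*:\mathcal Q_G\to\operatorname{QCoh}(E_T)$ detects equivalences, dualizability and invertibility.

For a finite $G$-complex $X$, Lemma 3.1 shows that the rings $C(X\times(G/T)^{\bullet+1};U)$ define a dualizable object $\mathcal O_G(X)\in\mathcal Q_G$, symmetric monoidally in $X$. We have
$$\Gamma(\mathcal O_G(X)\otimes N)\simeq\mathsf H_G(X;N),\qquad \Gamma(\mathcal O_G(G/T)\otimes F)\simeq\Gamma(E_T,\pi^*F).\tag{2}$$
The first formula is Lemma 3.2. The second holds because the shifted simplicial object $\mathcal R_{\bullet+1}$ is split over $E_T$.

The functor $X\mapsto\mathcal O_G(X)^\vee$ preserves finite colimits, and its reduced version inverts representation spheres. By (I2c) it extends to a symmetric monoidal left adjoint $h_G:\mathrm{Sp}^G\to\mathcal Q_G$. Put
$$TMF_G=h_G^R(\mathcal O).$$
By (2), this represents $\mathsf H_G(-;TMF)$ on $G$-spaces.

Let $f:G\to G'$ be a homomorphism of admissible groups, with $f(T)\subset T'$. It induces a map of groupoids, and Lemma 3.1 gives $f^*h_{G'}\simeq h_Gf^*$. We obtain a ring map $f^*TMF_{G'}\to TMF_G$. If $f$ is injective on $H\subset G$, the map on $H$-fixed points is the identity of $\mathsf H_H(pt;TMF)$.

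For an arbitrary compact Lie group $H$, define $TMF_H$ by restriction along an embedding in an admissible group, for instance $SU(n)$. Comparing two embeddings with their product shows that the result is independent of the choice. These spectra are compatible with restriction to subgroups.

## 4. The underlying classical stack

Let $G$ be simple and simply connected. With $\mathsf A$ as in (I6), put
$$\mathbb P=[(\operatorname{Spec}\mathsf A\setminus\text{vertex})/\mathbb G_m].$$
Locally on the chart, this is the weighted projective stack $\mathbb P(g_0,\dots,g_r)$.

Let $Y^\times$ be the complement of the zero section in $\Theta^{-1}$. The quotient map $Y^\times\to Y^\times/W$ is a finite surjection of regular schemes, hence flat. Dividing by $\mathbb G_m$ gives a finite faithfully flat map $Y\to\mathbb P$.

**Proposition 4.1.** The classical groupoid underlying $\mathcal R_\bullet$ is the Čech nerve of $Y\to\mathbb P$.

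*Proof.* Both groupoids receive a map from the action groupoid of $W$ on $Y$. For $\mathcal R_\bullet$ it comes from the right action of $W$ on $G/T$. Through the source maps we get two locally free $\mathcal O_Y$-algebras, with homomorphisms
$$\pi_0\mathcal O_T(G/T)\longrightarrow\prod_{w\in W}\mathcal O_Y\longleftarrow\mathcal O_{Y\times_{\mathbb P}Y}.$$
The left map is restriction to the fixed points $wT$. The index $w$ corresponds to the arrow $y\to w^{-1}y$. We compare the two maps at a codimension-one point $y\in Y$.

If $y$ is the generic point of a fibre, its inertia group in $W$ is trivial and it lies on no $D_\alpha$. Otherwise $y$ has characteristic zero, and a nontrivial inertia element is a reflection. Coroots are primitive in $\Lambda_G$, so the fixed scheme of $s_\alpha$ is $D_\alpha$. Distinct root divisors meet in codimension two. There are therefore two cases.

*Suppose $y$ lies on no root divisor.* Each non-fixed point of $G/T$ has its $T$-isotropy in a root kernel, as one sees in the Bruhat cells. So the left map is an isomorphism at $y$. The right map is also an isomorphism, because the inertia is trivial.

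*Suppose $y$ lies on exactly one root divisor $D_\alpha$.* Near $y$ we may replace $G/T$ by $(G/T)^{\ker\alpha}$, since every other point has isotropy in a different root kernel. This fixed set is a disjoint union of spheres $S^\alpha$ joining $wT$ to $s_\alpha wT$. Hence the left algebra at $y$ is
$$\{(f_w): f_w\equiv f_{s_\alpha w}\bmod I(D_\alpha)\}.\tag{3}$$

For the right algebra, let $B$ be the strict henselization of $Y^\times$ at the generic point over $y$. The inertia group there is $I=\langle s_\alpha\rangle$, because $s_\alpha$ acts trivially on $\Theta|_{D_\alpha}$. The right algebra becomes a product of copies of $B\otimes_{B^I}B$, indexed by the pairs $\{w,s_\alpha w\}$.

The ring $B$ is a discrete valuation ring of residue characteristic zero. It has a uniformizer $t$ with $s_\alpha t=-t$. Therefore $B\otimes_{B^I}B=\{(f,g):f\equiv g\bmod t\}$. Since $D_\alpha$ is reduced in characteristic zero, this is again (3).

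Both algebras thus embed in $\prod_W\mathcal O_Y$ and agree in codimension one. They are locally free and $Y$ is normal, so they coincide. Finally, $W^n\times Y$ is schematically dense in the $n$-th term of either nerve, and all these schemes are separated. So the identification respects the groupoid structures. ∎

**Corollary 4.2.** Let $G$ be a torus, or simple and simply connected. Then $\Gamma$ preserves colimits on $\mathcal Q_G$, and $\mathcal Q_G\simeq\mathcal C_G$, with $\Gamma$ corresponding to $G$-fixed points. This category is generated under colimits by modules induced from $T$.

*Proof.* For a torus put $\mathbb P=Y$. Over a chart, each $F\in\mathcal Q_G$ has quasi-coherent homotopy sheaves on $\mathbb P$. Refining $\mathcal R_\bullet$ by a finite affine cover of $Y/W$ gives a spectral sequence
$$H^s(\mathbb P,\pi_tF)\Longrightarrow\pi_{t-s}\Gamma(F).\tag{4}$$
Quasi-coherent cohomology on $\mathbb P$ commutes with sums and vanishes for $s>\dim T$. Hence $\Gamma$ preserves colimits over each chart and commutes with change of chart. By (I1) it preserves colimits globally.

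Choose a faithful complex representation $V$. The sheaf $\mathcal N=\pi^*h_G(S^V)$ has ample $\pi_0$. Suppose that $F$ is right orthogonal to all shifts of all $h_G(G/T_+\wedge S^{-mV})$. By (2) and (I1), $\Gamma(E_T,\pi^*F\otimes\mathcal N^m)=0$ over every chart.

For large $m$, sections of $\pi_0\mathcal N^m$ lift to $\mathcal N^m$, and their nonvanishing loci form an affine cover. Inverting these sections shows that $\pi^*F=0$. So the objects $h_G(G/T_+\wedge S^{-mV})$ and their shifts generate $\mathcal Q_G$.

It follows that $h_G^R$ is conservative. It preserves colimits because the unit of $\mathcal Q_G$ is compact. It satisfies the projection formula because $\mathrm{Sp}^G$ is generated by dualizable objects. Now apply (I3). ∎

Using an embedding in $SU(n)$ and (2), we also see that $N_G$ represents $\mathsf H_G(-;N)$ for every compact Lie group $G$.

**Lemma 4.3.** Let $u\in\pi_0\Gamma(E_T,\mathcal O)$. If $e^*u\in\pi_0TMF$ is a unit, then $u$ is a unit. If $e^*u=0$, then $u$ is nilpotent.

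*Proof.* Over each chart, $u$ and $e^*u$ have the same image in $H^0(Y,\mathcal O)=\pi_0R$. In the first case, $u$ acts invertibly on $\mathcal O$. In the second case $\mathcal O[u^{-1}]=0$, so $\Gamma(\mathcal O)[u^{-1}]=0$. ∎

## 5. Proof of Theorem A

Put $\Omega_G=\Sigma^{-\mathfrak g}TMF_G$. For $H\subset G$, the Wirthmüller isomorphism shows that coinduction $\mathcal C_H\to\mathcal C_G$ has right adjoint $\Sigma^{\mathfrak g-\mathfrak h}\operatorname{res}$. This adjoint sends $\Omega_G$ to $\Omega_H$. The counit is the projection $G/H_+\wedge\Omega_G\to\Omega_G$. On fixed points it gives the transfer
$$\operatorname{tr}_H^G:\Omega_H^H\to\Omega_G^G.$$
These transfers are transitive.

A $TMF$-linear map $t:\Omega_G^G\to TMF$ induces maps
$$\delta_{M,N}:\operatorname{Hom}_{TMF_G}(M,\Omega_G\otimes_{TMF}N)\to\operatorname{Hom}_{TMF}(M^G,N).$$
Call $t$ *perfect* if all these maps are equivalences. Call $t$ a *trace* if $t\circ\operatorname{tr}_1^G$ is an equivalence.

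Both sides of $\delta$ send colimits in $M$ to limits. By adjunction, we also have:

$(*)$ The map $\delta$ for $t$ and the coinduction of $M'\in\mathcal C_H$ is the map $\delta$ for $t\circ\operatorname{tr}_H^G$ and $M'$.

In particular, if $t$ is perfect, so is $t\circ\operatorname{tr}_H^G$.

**Step 1: every torus has a perfect map.** The category $\operatorname{QCoh}(E)$ is generated by the $\mathcal O(me)$, hence by $\mathcal O$ and $e_*\mathcal O$. By (I2b), $\Gamma(E,\mathcal O)$ has basis $1,x$, where $x$ is the transfer of $1$. Define $t$ by $t(1)=0$ and $t(x)=1$.

The object $e_*\mathcal O$ is coinduced from the trivial group, so $\delta$ is an equivalence on it by $(*)$. On $\mathcal O$, the map $\delta$ is given, up to signs, by the invertible matrix
$$\begin{pmatrix}0&1\\1&t(x^2)\end{pmatrix}.$$
Thus $t$ is perfect. External products of these two objects generate $\operatorname{QCoh}(E^r)$. The Künneth formula now shows that $t^{\otimes r}$ is perfect for $\mathbb T^r$.

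**Step 2: every trace for a torus is perfect.** Let $t_0$ be perfect; it is a trace by $(*)$. Since $\delta_{\Omega_T,TMF}$ is an equivalence, any other map has the form $t=t_0(u\cdot-)$ with $u\in\pi_0\Gamma(E_T,\mathcal O)$. Linearity of the transfer gives
$$t\circ\operatorname{tr}_1^T=(e^*u)\,t_0\circ\operatorname{tr}_1^T.$$
If $t$ is a trace, $u$ is a unit by Lemma 4.3. Hence $t$ is perfect.

**Step 3: $SU(n)$ has a trace.** Let $G=SU(n)$ with $n\ge2$, and let $V=\mathbb C^n$. Since $S(V)=SU(n)/SU(n-1)$, the cofibre of $\operatorname{tr}_{SU(n-1)}^{SU(n)}$ is $\Gamma(h_G(S^{V-\mathfrak g}))$.

We have $k(V)=1$ and $k(\mathfrak g)=n$. So the nonzero homotopy sheaves of $h_G(S^{V-\mathfrak g})$ are line bundles of degree $1-n$ on a $\mathbb P^{n-1}$-bundle. These have no cohomology. By (4), the cofibre vanishes.

By induction on $n$, the transfer $\operatorname{tr}_1^{SU(n)}$ is an equivalence. Its inverse $t$ is a trace.

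**Step 4: every compact Lie group has a perfect map.** The map $t\circ\operatorname{tr}_T^{SU(n)}$ is a trace, so it is perfect by Step 2. By $(*)$, the map $\delta$ for $t$ is an equivalence on all modules coinduced from $T$. By Wirthmüller these are the same as the induced modules, which generate by Corollary 4.2. Hence $t$ is perfect. Every compact Lie group embeds in some $SU(n)$, so $(*)$ gives the claim.

**Step 5: conclusion.** Taking $N=I_{\mathbb Z}TMF$ gives, naturally in $M$,
$$I_{\mathbb Z}(M^G)\simeq\operatorname{Hom}_{TMF}(M^G,I_{\mathbb Z}TMF)\simeq\operatorname{Hom}_{TMF_G}(M,\Omega_G\otimes_{TMF}I_{\mathbb Z}TMF).$$
Substituting (1) and applying Yoneda proves the duality.

If $M$ is dualizable, $\delta$ identifies $\operatorname{Hom}_{TMF}(M^G,N)$ with $(\Sigma^{-\mathfrak g}M^\vee)^G\otimes_{TMF}N$ for all $N$. This proves the last assertion. ∎

## 6. Proof of Theorem B

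Over a chart, let $X$ be $E_T$ for a torus, or the quotient stack of $\mathcal R_\bullet$ for a simple simply connected group. Let $X^\heartsuit$ be its classical stack. Write $\operatorname{Line}(X)$ for the space of sheaves locally equivalent to $\mathcal O$, and $\operatorname{Line}(X^\heartsuit)$ for the ordinary Picard groupoid.

**Lemma 6.1.** Let $f:X'=E_{T'}\to X$ be induced by a homomorphism from a torus $T'$, possibly trivial. Suppose $f$ induces an isomorphism on $H^*(-,\mathcal O)$ of the classical stacks. Then
$$\operatorname{Line}(X)\simeq\operatorname{Line}(X')\times_{\operatorname{Line}(X'^\heartsuit)}\operatorname{Line}(X^\heartsuit).$$

*Proof.* For an $E_\infty$-ring $C$, regard the Picard spaces as connective spectra. There is a fibre sequence
$$\kappa(C)\to\operatorname{Line}(C)\to\operatorname{Line}(\pi_0C),$$
where $\pi_j\kappa(C)=\pi_{j-1}C$ for $j\ge2$, and the other homotopy groups vanish.

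Choose compatible affine covers as in (4), and totalize in spectra over their Čech nerves. The totalization of $\kappa$ has a spectral sequence with terms
$$H^s(X^\heartsuit,\mathcal O)\otimes_{\pi_0R}\pi_{j-1}R,\qquad j\ge2.$$
It converges strongly because $s$ is bounded. So $f$ induces an equivalence on the totalizations of $\kappa$. The square of the other four totalizations is therefore cartesian. Apply $\Omega^\infty$. ∎

**Part 1.** Call a twist $P$ *rigidified* if it is equipped with a trivialization of its underlying $TMF$-module $e^*P$. Every twist is the product of a rigidified twist and a unique element of $\operatorname{Pic}(TMF)=\mathbb Z/576$. By (I4) and the connectedness of $Y$, a rigidified twist is locally equivalent to $\mathcal O$.

Over a chart we have $H^*(\mathbb P,\mathcal O)=\pi_0R$. Apply Lemma 6.1 with $T'=1$. It identifies the space of rigidified twists over that chart with the groupoid of rigidified line bundles on $\mathbb P$.

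This groupoid is the discrete set $\mathbb Z$. Indeed, a line bundle on $\mathbb P$ extends equivariantly across the vertex of the regular scheme $\operatorname{Spec}\mathsf A$, since the vertex has codimension at least two. It is therefore $\mathcal O(k)$ tensored with a line bundle from the base. Its automorphisms also come from the base.

These identifications are compatible with change of chart, and $\mathcal M$ is connected. So the space of global rigidified twists is $\mathbb Z$ as well. Let $\mathcal L_G$ correspond to $\mathcal O(1)$.

A rigidified twist is thus determined by the Néron–Severi class of its restriction to $Y$, and $\mathcal L_G$ has class $b_G$. A homomorphism of Dynkin index $d$ pulls $b_G$ back to $d\,b_{G'}$. This proves part 1.

**Part 2.** The twist $\Sigma^{V-\dim V}TMF_G$ admits a rigidification and has class $\sum\chi_i\otimes\chi_i=k(V)b_G$.

**Part 3.** On $\mathbb P(g_0,\dots,g_r)$, the sheaf $\mathcal O(k)$ has no higher cohomology for $k>-h^\vee$. Its sections have a basis indexed by the solutions of $\sum g_im_i=k$ with $m_i\ge0$. These solutions correspond to the dominant weights of level at most $k$. Apply (4) and (I1).

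**Part 4.** Since $k(\mathfrak g)=h^\vee$, part 2 gives $\Omega_G\simeq\Sigma^{-\dim G}\mathcal L_G^{-h^\vee}$. Apply Theorem A to $M=\mathcal L_G^{-k-h^\vee}$. ∎

## 7. Proof of Theorem C

### Twists for tori

For a character $\chi$ of a torus $T$, put $J(\chi)=\Sigma^{-2}h_T(S^\chi)=\Sigma^{-2}\chi^*\mathcal O(e)$. The next lemma constructs the line bundles postulated in [GKMP], up to equivalence.

**Lemma 7.1.** There is a unique homomorphism $b\mapsto J_b$, from integral symmetric forms on the cocharacter lattice to $\operatorname{Pic}(E_T)$, such that $J_{\chi\otimes\chi}=J(\chi)$. It is natural in $T$.

*Proof.* The weight lattice of $Spin(7)$ has a basis $x,y,z$ in which the nonzero vector weights are $\pm(x+y),\pm(y+z),\pm(x+z)$. The spin weights are then $\pm x,\pm y,\pm z,\pm(x+y+z)$. Both representations have $k=1$. Theorem B(2) therefore gives
$$J(x+y+z)\otimes J(x)\otimes J(y)\otimes J(z)\simeq J(x+y)\otimes J(y+z)\otimes J(x+z).$$
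By pullback this holds for any three characters of any torus. Also $J(-\chi)\simeq J(\chi)$.

These are the defining relations of Whitehead's universal quadratic functor. For the lattice $\hat T$, that functor is $(\hat T\otimes\hat T)^{\Sigma_2}$, with universal map $\chi\mapsto\chi\otimes\chi$. ∎

**Lemma 7.2.** For $G$ as in Theorem C, we have $\pi^*\mathcal L_G\simeq J_{b_G}$. Restriction gives an equivalence $TMF_G(1)\simeq\Gamma(E_T,J_{b_G})$.

*Proof.* In types $A$ and $D$, the first claim is Theorem B(2) for the standard representation. The cases $E_6$ and $E_7$ follow from $E_8$ by restriction.

Let $G=E_8$ and $P=\pi^*\mathcal L_G\otimes J_{b_G}^{-1}$. The homomorphisms from $Spin(16)$ and $SU(9)$ to $E_8$ induce isometric inclusions of coroot lattices, of index $2$ and $3$. Let $f_2,f_3$ be the resulting isogenies onto $E_T$. Types $A$ and $D$ show that $f_2^*P$ and $f_3^*P$ are trivial.

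The rigidified line bundle $\pi_0P$ has class zero, so it is a section of the dual abelian scheme. This section is killed by $2$ and by $3$, because multiplication by $p$ factors through $f_p$. Hence $\pi_0P$ is trivial.

After inverting $p\in\{2,3\}$, the map $f_p$ induces an isomorphism on
$$H^*(Y,\mathcal O)=\textstyle\bigwedge^*(\hat T\otimes H^1(E,\mathcal O)).$$
Lemma 6.1 applies on each chart of $\mathcal M[1/p]$, and hence globally. The map $f_p$ is also an isomorphism on classical global units. The Mayer–Vietoris sequence of that cartesian square shows that $P$ is trivial over $\mathcal M[1/p]$.

Put $B=\pi_0\Gamma(E_T,\mathcal O)$. The $B$-module $\pi_0\Gamma(P)$ becomes free of rank one after inverting $2$, and also after inverting $3$. So it is invertible. By Lemma 4.3 and (I5), $B_{\mathrm{red}}=\mathbb Z[j]$, which gives $\operatorname{Pic}(B)=0$. A generator of $\pi_0\Gamma(P)$ trivializes $P$ over both open sets, hence everywhere. This proves the first claim.

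Over a chart, both modules in the second claim are even. On $\pi_0$ the restriction map is the inclusion $H^0(Y,\Theta)^W\subset H^0(Y,\Theta)$. The source has rank $\#\{i:g_i=1\}$, and the target has rank $\det b_G$ by Riemann–Roch. In simply laced type both numbers equal $|Z(G)|$. The target is torsion-free, so $W$ acts trivially on it. ∎

### Characters

The function
$$\vartheta=(y^{1/2}-y^{-1/2})\prod_{m\ge1}\frac{(1-q^my)(1-q^my^{-1})}{(1-q^m)^2},\qquad y=e^{2\pi iz},$$
is a Jacobi form of weight $-1$ and index $1/2$, with divisor $e$.

Write $b=\sum n_\chi\,\chi\otimes\chi$ with all $\chi\ne0$. A class $v\in\pi_{2m}\Gamma(J_b)$ gives a section $F$ of $\mathcal O(\sum n_\chi D_\chi)\otimes\omega^{m+\sum n_\chi}$, where $\omega$ is the Hodge bundle. As in [TY], its character is
$$\operatorname{ch}(v)=F\prod\vartheta(\chi(z))^{n_\chi}.$$
It is a holomorphic function obeying the Jacobi transformation laws of weight $m$ for the form $b$.

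This identification of line bundles is determined by its restriction to the zero section, where integral trivializations differ by $\mathbb Z[j]^\times=\{\pm1\}$. So, up to sign, the character is independent of the choices and commutes with pullback.

### The lattice class

Let $J_\Lambda$ be the line bundle attached to $\Lambda$ and its form. Riemann–Roch gives $\Gamma(E,\mathcal O(e))\simeq TMF$, so $\Gamma(J_{(1)})\simeq\Sigma^{-2}TMF$. By (I2b), $\Gamma(J_{(-1)})$ is invertible.

The classification of odd indefinite unimodular forms gives $\Lambda\oplus(-1)\cong(1)^n\oplus(-1)$. Lemma 7.1 and the Künneth formula then yield
$$\Gamma(J_\Lambda)\simeq\Sigma^{-2n}TMF.\tag{5}$$
Let $v_\Lambda$ be a generator. Its section $F$ is nonzero on every fibre over $\mathcal M$, because sections of an ample line bundle on an abelian scheme commute with base change.

**Lemma 7.3.** $\operatorname{ch}(v_\Lambda)=\pm\theta_\Lambda/\eta^{3n}$.

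*Proof.* Every characteristic vector has square congruent to $n$ modulo $8$. Together with Poisson summation, this shows that $\theta_\Lambda$ has the same weight and modular multiplier as $\theta_{\mathbb Z^n}=\eta^{3n}\prod_i\vartheta(z_i)$. Thus $\theta_\Lambda/\eta^{3n}$ and $\operatorname{ch}(v_\Lambda)$ obey the same Jacobi transformation laws.

On each complex fibre, both are nonzero sections of a principal polarization. Their ratio $c$ is therefore a nowhere vanishing holomorphic $SL_2(\mathbb Z)$-invariant function on the upper half-plane.

Expand along the zero section of the Tate curve, whose formal group over $\mathbb Z((q))$ is multiplicative. There $\vartheta$ equals $y^{-1/2}(y-1)$ times a unit. Also $\sum n_\chi\chi$ is characteristic, so it is congruent to $w$ modulo $2$. Consequently
$$y^{-w/2}\operatorname{ch}(v_\Lambda)\in\mathbb Z((q))[[y_1-1,\dots,y_n-1]].$$
This series is nonzero modulo every prime $p$, because $F$ is nonzero on the abelian variety over $\mathbb F_p((q))$. By its definition, $y^{-w/2}\theta_\Lambda/\eta^{3n}$ lies in the same ring and is also nonzero modulo every prime.

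Comparing a nonzero Taylor coefficient shows that $c$ is meromorphic at the cusp. So $c$ is a polynomial in $j$ without zeros, hence a constant. Both series are integral and nonzero modulo every prime, so $c=\pm1$. ∎

Pull $v_\Lambda$ back along $\Lambda_G\subset\Lambda$, apply Lemma 7.2, and fix the sign using Lemma 7.3. This gives the class in $TMF_G^{2n+\tau}(pt)$ asserted in Theorem C.

For $G=E_8$ and $\Lambda=\Lambda_G$, equation (5) gives $TMF_{E_8}(1)\simeq\Sigma^{-16}TMF$. The generator $\tilde e_8$ has character $\theta_{E_8}/\Delta$.

On a root $SU(2)$, the function $\theta_{E_8}$ restricts to the Jacobi–Eisenstein series $E_{4,1}$. So the restriction of $\tilde e_8$ has character $E_{4,1}/\Delta$, which is the character of $\check e_8$ [TY, §4.2]. It remains to show that the character determines this class.

The cofibre sequence $SU(2)_+\to S^0\to S^{\mathbb C^2}$, the Wirthmüller isomorphism and Theorem B give a cofibre sequence
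$$\Sigma^{-4}TMF\to TMF_{SU(2)}(1)\to TMF.$$
Hence there is an exact sequence
$$\pi_{-15}TMF\to\pi_{-12}TMF\to\pi_{-16}TMF_{SU(2)}(1)\to\pi_{-16}TMF.$$
By (I5), the third group is torsion-free. The character map is rationally injective, since the moduli stack over $\mathbb Q$ has no higher quasi-coherent cohomology. It is therefore injective on this group, and $\tilde e_8$ restricts to $\check e_8$. ∎
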